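# Weierstrass functions have continuous local times and regularise like noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $b\ge2$ be an integer and $0<\alpha<1$. We prove that the Weierstrass function $\sum b^{-\alpha n}\cos(2\pi b^nt)$ has a bounded, jointly Hölder continuous local time. The same holds with any real analytic periodic function in place of the cosine, unless the sum is itself analytic. This answers a 1980 question of Geman and Horowitz for every integer base and every Hölder exponent; it was known only for very large $b$. We also prove that these functions and their vector-valued analogues are $\rho$-irregular for all $\rho<\frac1{2\alpha}-\frac12$, uniformly under Lipschitz perturbations. In particular we obtain explicit paths that regularise differential equations in every dimension, including an explicit infinitely regularising path.

## 1. Introduction

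### 1.1 The problem and previous results

A function $f$ has *local time* $\ell_I$ on an interval $I$ if $\int_I F(f(t))\,dt=\int F(y)\ell_I(y)\,dy$ for all bounded Borel $F$. A path $w:[0,1]\to\mathbb R^d$ is *$(\gamma,\rho)$-irregular* if
$$\Big|\int_s^te^{i\xi\cdot w(r)}dr\Big|\le C|t-s|^\gamma|\xi|^{-\rho},$$
and *$\rho$-irregular* if this holds for some $\gamma>1/2$. These properties drive pathwise regularisation by noise.

Fractional Brownian motion of index $\alpha$ is $\rho$-irregular for $\rho<1/(2\alpha)$, by Catellier and Gubinelli [CG]. Galeati and Gubinelli [GG], seeking regularisation by noise "without probability", proved the same for a prevalent $\alpha$-Hölder path. One of their stated motivations was the difficulty of verifying irregularity for a *given* function. Geman and Horowitz [GH] had already asked whether the Weierstrass function has a local time.

Let $b\ge2$ be an integer, let $\phi$ be real analytic and $1$-periodic, and put
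$$W(t)=\sum_{n\ge0}\lambda^n\phi(b^nt),\qquad \lambda=b^{-\alpha}.$$

- **Prescribed $\phi$.** The best result is due to Leclerc, Sabri and Sahlsten [LSS]. They prove that $\int_0^1e^{i\xi W}$ decays polynomially with an unspecified exponent, and with exponent $c(\phi)/\alpha$ for $b$ large in terms of $\lambda$ and $\phi$. This gives a local time for large $b$. For the cosine and $\lambda=1/2$, their crude threshold for decay $|\xi|^{-N}$ is $b\ge 2^{10^7N}$. They conjecture absolute continuity whenever $b\lambda\ne1$.
- **Typical functions.** Local times are known for random coefficients [Ro]. For prevalent $\phi$ there is an $L^2$ local time, which is continuous if $\alpha<1/2$ [BKM]; see also [ABK].
- **Dimension.** For $0<\alpha<1$ the graph has Hausdorff dimension $2-\alpha$ unless $W$ is analytic [BBR, Sh, RS]. This was recently extended to real $b$; see [Li]. It does not imply that a local time exists.
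- **The endpoint.** At $\alpha=1$ the local time can fail to exist [Bu].

### 1.2 Results

Write $[\psi]_\beta$ for the $\beta$-Hölder seminorm on $[0,1]$.

**Theorem A.** *Let $0<\alpha<1$ and suppose that $W$ is not real analytic. Let $\alpha<\beta\le1$ and $L<\infty$. There are $C,c>0$ such that, whenever $[\psi]_\beta\le L$, the function $f=W+\psi$ has a local time on every interval $I\subset[0,1]$, and*
$$\ell_I(y)\le C|I|^{1-\alpha},\qquad|\ell_I(y)-\ell_I(y')|\le C|I|^{1-\alpha-\alpha c}|y-y'|^c .$$
*In particular $(t,y)\mapsto\ell_{[0,t]}(y)$ is jointly Hölder continuous.*

The first bound is sharp up to the constant, since $f(I)$ has length $O(|I|^\alpha)$.

**Corollary 1.** *Let $f$ be as in Theorem A.*

1. *The graph of $f$ has positive and finite $(2-\alpha)$-dimensional Hausdorff measure, and Assouad dimension $2-\alpha$.*
2. *Every level set satisfies $\mathcal H^{1-\alpha}(f^{-1}(y))\le C$. This measure is positive for all $y$ in an open dense subset of the range, which contains $f(t)$ for almost every $t$.*

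Part 1 strengthens the theorems of Shen and of Ren and Shen, which are not used in the proof. The Assouad dimension was asked for in [Fr, Question 17.11.1] and is listed as unknown in [XL]; see [Ch, YSLL] for recent work on that question.

For $0\le\alpha<1$, call a scalar function $\phi$ *nondegenerate* if
$$A_m:=\sum_{l\ge0}\lambda^{-l}\hat\phi(mb^l)\ne0\quad\text{for some integer $m$ not divisible by } b.$$
The cosine is always nondegenerate.

**Theorem B.** *Let $0\le\alpha<1$, and let $a_n>0$ be summable with $a_{n+1}/a_n\to\lambda=b^{-\alpha}$. Let $\phi:\mathbb R\to\mathbb R^d$ be real analytic and $1$-periodic, with $\mathbf e\cdot\phi$ nondegenerate for every unit vector $\mathbf e$. Put $w(t)=\sum_{n\ge0}a_n\phi(b^nt)$. Suppose that $\rho,\gamma>0$ satisfy $\alpha\rho<\frac{1-\alpha}2$ and $\gamma<1-\alpha\rho$. Then*
$$\Big|\int_s^te^{i\xi\cdot(w(r)+\psi(r))+ipr}\,dr\Big|\le C(1+\operatorname{Lip}\psi)\,|t-s|^\gamma|\xi|^{-\rho}$$
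*for all $0\le s<t\le1$, $\xi\ne0$, $p\in\mathbb R$ and Lipschitz $\psi:[0,1]\to\mathbb R^d$.*

So $w$ is $\rho$-irregular for every $\rho<\frac1{2\alpha}-\frac12$. This is the exponent that [CG, GG] give for fractional Brownian motion and for prevalent paths when the bound must hold for all Lipschitz perturbations at once. For $\psi=0$ it falls short of the generic exponent $\frac1{2\alpha}$, and we do not close that gap. When $a_n=\lambda^n$, the condition $\gamma\le1-\alpha\rho$ is necessary [GG, §5.2].

**Corollary 2.** *Let $w$ be as in Theorem B and let $v:\mathbb R^d\to\mathbb R^d$ be bounded and Borel. Assume either that $\alpha<1/(d+3)$, or that $v$ is continuous and $\int(1+|\xi|)^\sigma|\hat v(\xi)|\,d\xi<\infty$ for some $\sigma\ge0$ with $\sigma>\frac32-\frac1{2\alpha}$. Then*
$$x(t)=x_0+\int_0^tv(x(r))\,dr+w(t)$$
*has a unique solution on $[0,1]$, and it is locally Lipschitz in $x_0$.*

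The threshold $\frac32-\frac1{2\alpha}$ is the one obtained in [GG, §3.2] for bounded drifts and almost every $w\in C^\alpha$.

**An explicit infinitely regularising path.** Take $b=2$ and $\phi(t)=(\cos2\pi t,\cos6\pi t,\dots,\cos2\pi(2d-1)t)$. By Theorem B with $\alpha=0$, the path
$$w(t)=\sum_{n\ge0}(n+1)^{-2}\phi(2^nt)$$
is $(\gamma,\rho)$-irregular for all $\gamma<1$ and all $\rho<\infty$. Hence it has a $C^\infty$ local time. By [GG, §3.2], it gives the equation above a smooth flow for every distributional drift with $(1+|\xi|)^\sigma\hat v\in L^1$ for some $\sigma\in\mathbb R$. The examples of this phenomenon in [GG, HP] are random or generic.

**Two problems from [LSS, §1.6].** The operator $(Hu)(k)=\sum_na_n(u(k+b^n)+u(k-b^n))$ on $\ell^2(\mathbb Z)$ is unitarily equivalent to multiplication by $2\sum a_n\cos(2\pi b^nt)$. For $a_n=\lambda^n$ with $1/b<\lambda<1$, Theorem A shows that its spectrum is purely absolutely continuous. This completes the absolutely continuous half of their conjecture (e). For $a_n=(n+1)^{-2}$, Theorem B gives $\|e^{-itH}\|_{\ell^1\to\ell^\infty}=O(|t|^{-N})$ for every $N$, which answers their question (d).

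### 1.3 Method

For Theorem A we let $D$ be the largest growth exponent of a level set. We show that high-frequency pieces of the occupation measure are smaller, in supremum norm and by a power, than the trivial bound given by $D$. This forces $D=1-\alpha$ and then yields Hölder continuity. The cancellation is in the spirit of Dolgopyat [Do], but it takes place on a near-extremal level set. An entropy argument supplies the pairs of intervals whose phases cannot both be aligned.

For Theorem B we use twisted transfer operators, as in [LSS]. Their norms are controlled by a count of nearly tangent branches, an idea from [Ts, AGT, Fa]. Optimal counts of this kind were known for generic data; see for example [NTW]. We prove the optimal count for every nondegenerate analytic $\phi$. That argument uses fibre entropy as in [Le, FH], and is related to the use of pairs of analytic branches in [GS].

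Throughout, logarithms and Shannon entropies $H$ are in base $b$, and $\kappa=b^{\alpha-1}=1/(b\lambda)<1$.

## 2. Slope functions

If $0<\alpha<1$ and $W$ is not analytic, then $\phi$ is nondegenerate. Indeed, for $b\nmid m$ we have $\hat W(mb^K)=\lambda^K\sum_{l\le K}\lambda^{-l}\hat\phi(mb^l)$. If $A_m=0$, this equals $-\sum_{l\ge1}\lambda^{-l}\hat\phi(mb^{K+l})$, which is exponentially small in $|m|b^K$.

Now let $0\le\alpha<1$ and let $\phi$ be scalar and nondegenerate. For $j=(j_0,j_1,\dots)\in\{0,\dots,b-1\}^{\mathbb N}$ put $[j]_k=\sum_{l<k}j_lb^l$. We identify nonnegative integers with their digit sequences. Define
$$S_n(z,j)=\sum_{k=1}^n\kappa^k\phi'\Big(\frac{z+[j]_k}{b^k}\Big),\qquad S=S_\infty .$$
The function $S$ is real analytic in $z$, its $z$-derivatives are continuous in $(z,j)$, and $|\partial_z^\nu(S-S_n)|\le C_\nu\kappa^n$. Moreover
$$S(z,j)=S_p(z,j)+\kappa^pS\Big(\frac{z+[j]_p}{b^p},(j_p,j_{p+1},\dots)\Big).\tag{2.1}$$
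The following separation property is due to Ren and Shen [RS]. We include a short proof.

**Lemma 2.1.** *(a) If $j\ne j'$, then $S(\cdot,j)\not\equiv S(\cdot,j')$.*

*(b) There are $q\in\mathbb N$ and $c_0>0$ such that, if $z\in[0,1]$ and $[j]_p\ne[j']_p$, then*
$$\max_{0\le\nu<q}|\partial_z^\nu(S(z,j)-S(z,j'))|\ge c_0b^{-qp}.$$

*Proof.* Expanding $\phi'$ writes $S(\cdot,j)$ as an absolutely convergent series of exponentials. Choose $m$ with $b\nmid m$ and $A_m\ne0$. For $K\ge1$, the coefficient of $e^{2\pi imz/b^K}$ is
$$2\pi im\,\kappa^KA_m\,e^{2\pi im[j]_K/b^K}.$$
If the two functions agree, then $b^K$ divides $m([j]_K-[j']_K)$ for all $K$. For fixed $p$ and large $K$ this gives $[j]_p=[j']_p$, which proves (a).

By analyticity, some derivative of the difference is nonzero at each point of the compact set $\{(z,j,j'):z\in[0,1],\,j_0\ne j_0'\}$. So there are $q,c_0$ such that the maximum in (b) is at least $c_0$ on this set. Now apply (2.1) at the first index where $j$ and $j'$ differ, and use $\kappa\ge1/b$. ∎

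## 3. Proof of Theorem A

### 3.1 Reduction to an oscillatory estimate

Enlarge $L$ so that $\kappa\|\phi'\|_\infty+b^{\alpha-\beta}L\le L$, and let $\mathcal F=\{W+\psi:[\psi]_\beta\le L\}$. This class is invariant under adding constants. Let $\mathcal D_m$ be the set of intervals $I=[a_I,a_I+b^{-m})\subset[0,1)$ with $b^ma_I\in\mathbb Z$. The identity $W(x)=\phi(x)+\lambda W(bx)$ and induction give
$$f_I(z):=\lambda^{-m}f(a_I+b^{-m}z)\in\mathcal F\qquad(f\in\mathcal F,\ I\in\mathcal D_m).\tag{3.1}$$
In particular $f$ oscillates by at most $C\lambda^m$ on $I$.

Let $M_k$ be the maximum, over $f\in\mathcal F$, of the number of intervals in $\mathcal D_k$ containing a point where $|f|\le\lambda^k$. Set
$$D=\limsup_{k\to\infty}\tfrac1k\log M_k .$$
The range of $W$ is covered by $O(\lambda^{-k})$ intervals of length $\lambda^k$, so $1-\alpha\le D\le1$. In particular $D>0$.

**Proposition 3.1.** *There is $\eta\in(0,1/2)$ with the following property. For every Schwartz function $\chi$ with spectrum in $[-1,1]$ there are $C,c>0$ such that*
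$$\Big|\int_0^1e^{iRf(x)}\chi(\eta Rf(x))\,dx\Big|\le CR^{-(1-D)/\alpha-c}\qquad(f\in\mathcal F,\ R\ge1).$$

*Proof of Theorem A from the proposition.* Let $\mu$ be the image of Lebesgue measure on $[0,1]$ under $f\in\mathcal F$. Put $R_l=(1+\eta)^l$. Choose a real $\zeta\in C_c^\infty(1-\eta,1+\eta)$ with $\sum_{l\in\mathbb Z}\zeta(\xi/R_l)=1$ for $\xi>0$. Then $\mu=\mu_{\rm low}+2\operatorname{Re}\sum_{l\ge0}\mu_l$ as distributions, where $\mu_{\rm low}$ is the convolution of $\mu$ with a fixed Schwartz function, and
$$\mu_l(y)=R_l\int_0^1e^{iR_l(f-y)}\chi(\eta R_l(f-y))\,dx,\qquad\chi(u)=\frac\eta{2\pi}\int\zeta(1+\eta s)e^{isu}ds .$$
The proposition, applied to $f-y$, gives
$$\|\mu_l\|_\infty\le CR_l^\sigma,\qquad\sigma=\frac{D-(1-\alpha)}\alpha-c .$$

Suppose $D>1-\alpha$, and decrease $c$ so that $\sigma>0$. Take a Schwartz function $G\ge\mathbf 1_{[-1,1]}$ with compact spectrum. For $r\le1$,
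$$\mu([-r,r])\le\int G(y/r)\,d\mu(y)\le Cr\Big(1+\sum_{1\le R_l\le C/r}R_l^\sigma\Big)\le Cr^{1-\sigma}.$$
Taking $r=C\lambda^k$ gives $M_kb^{-k}\le C\lambda^{k(1-\sigma)}$. Thus $D\le1-\alpha+\alpha\sigma=D-\alpha c$, which is impossible.

Hence $D=1-\alpha$ and $\|\mu_l\|_\infty\le CR_l^{-c}$. We may assume $c<\min(1,(1-\alpha)/\alpha)$. Bernstein's inequality gives $\|\mu_l'\|_\infty\le CR_l^{1-c}$. So $\mu$ has a bounded, $c$-Hölder density, uniformly in $f\in\mathcal F$.

By (3.1), the bounds of Theorem A follow for $I\in\mathcal D_m$. Up to a null set, any interval $I$ is a disjoint union of $b$-adic intervals, with at most $2b$ of each length. Summing two geometric series finishes the proof. ∎

The rest of this section proves Proposition 3.1. We will choose $r,p_*$ in §3.3, then $k$ in §3.4, and finally $K,\tau,\eta$ in §3.5. All of these depend only on $b,\alpha,\beta,\phi,L$. Terms written $O(1)$ or $o(n)$ may also depend on $\eta$, $\chi$ and the sequence introduced next.

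### 3.2 A majorant and a random interval

Suppose the proposition fails for this $\eta$ and some $\chi$. Then there is a sequence of pairs $(R,f)$, with $R\to\infty$ and $f\in\mathcal F$, along which
$$\Big|\int_0^1e^{iRf}\chi(\eta Rf)\,dx\Big|\ge b^{(D-1)n-o(n)},\tag{3.2}$$
where $n$ is defined by $\lambda^{-n}\le R<\lambda^{-n-1}$.

Let $\mathscr H$ be the Hilbert space of functions in $L^2(\mathbb R,(1+y^2)^{-2}dy)$ with spectrum in $[-1,1]$. Each $F\in\mathscr H$ equals $F*\vartheta$ for a fixed Schwartz function $\vartheta$, and convolution with a Schwartz function is bounded on this weighted $L^2$ space. So differentiation $\partial$ and evaluation at $0$ are bounded on $\mathscr H$. The operators
$$U_hF(y)=e^{ih}F(y+\eta h)$$
form the group $\exp(h(i+\eta\partial))$. Therefore, with an absolute constant $C$,
$$\|U_h-e^{ih}\|\le C\eta,\qquad\|U_h-U_{h'}\|\le C|h-h'|\qquad(|h|,|h'|\le4).\tag{3.3}$$
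Also $\|U_h\chi\|\le C_{\eta,\chi}(1+|h|)^{-2}$ for all $h$. Define
$$v(x)=U_{Rf(x)}\chi,\qquad V(I)=\int_Iv(x)\,dx\in\mathscr H .$$
The integral in (3.2) is the value of $V([0,1))$ at $0$.

For $I\in\mathcal D_n$ put
$$N_I=\lfloor Rf(a_I)\rfloor,\qquad Q(I)=C_*b^{-n}(1+|N_I|)^{-2}.$$
Since $Rf$ has bounded oscillation on $I$, we can choose $C_*$ independent of $n$ so that $Q(I)\ge\int_I\|v\|$. For $I\in\mathcal D_m$ with $m<n$, define recursively
$$Q^*(I)=\sum_{J\in\mathcal D_{m+1},\,J\subset I}Q(J),\qquad Q(I)=\max\big(\|V(I)\|,\ \lambda Q^*(I)\big).$$
By induction,
$$\|V(I)\|\le Q(I)\le Q^*(I)\le\lambda^{-1}Q(I).\tag{3.4}$$
The *defect* $d(I)=\log(Q^*(I)/Q(I))\in[0,\alpha]$ records the cancellation at $I$.

Choose random nested intervals $I_m\in\mathcal D_m$ as follows. Start from $I_0=[0,1)$, and pass from $I_m$ to its child $J$ with probability $Q(J)/Q^*(I_m)$. For $J\in\mathcal D_{m'}$ contained in $I\in\mathcal D_m$,
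$$\mathbb P(I_{m'}=J\mid I_m=I)=\frac{Q(J)}{Q(I)}\,b^{-d(I_m)-\dots-d(I_{m'-1})},\tag{3.5}$$
where the defects are taken along the chain from $I$ to $J$.

Let $x=\sum_{u=1}^n\omega_ub^{-u}$ be the left endpoint of $I_n$, and let $N=N_{I_n}$. We have $|f(x)-N/R|\le\lambda^n$. So (3.1) shows that, for $m+k\le n$,
$$\text{given $N$ and $I_m$, the interval $I_{m+k}$ takes at most $M_k$ values.}\tag{3.6}$$

**Lemma 3.2.** *We have $H(I_n\mid N)=Dn+o(n)$ and $\sum_{m<n}\mathbb E\,d(I_m)=o(n)$.*

*Proof.* By (3.5) and (3.2),
$$\begin{aligned}H(I_n)&=\log Q(I_0)-\mathbb E\log Q(I_n)+\sum_m\mathbb E\,d(I_m)\\&\ge Dn-o(n)+2\,\mathbb E\log(1+|N|)+\sum_m\mathbb E\,d(I_m).\end{aligned}$$
Gibbs' inequality gives $H(N)\le2\,\mathbb E\log(1+|N|)+O(1)$. Since $N$ is a function of $I_n$, we obtain
$$H(I_n\mid N)\ge Dn-o(n)+\sum_m\mathbb E\,d(I_m).$$
By (3.6), the left side is at most $Dn+o(n)$. ∎

### 3.3 Partners are frequent

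Let $q$ be as in Lemma 2.1. For an integer $r\ge1$, let $\mathcal P$ be the compact set of polynomials
$$P(z)=\sum_{\nu=0}^qd_\nu\frac{(z-z_0)^\nu}{\nu!},\qquad z_0\in[0,1],\quad|d_\nu|\le1,\quad\max_{\nu\ge1}|d_\nu|\ge b^{-qr}.$$
They are nonconstant and satisfy $|P|,|P'|\le3$ on $[0,1]$. For $I,I'\in\mathcal D_m$, call $I'$ a *partner* of $I$ if the function
$$g(z)=Rf(a_{I'}+b^{-m}z)-Rf(a_I+b^{-m}z)\tag{3.7}$$
satisfies $\|g-P\|_\infty+[g-P]_\beta\le\eta$ on $[0,1]$ for some $P\in\mathcal P$.

**Lemma 3.3.** *There are $r$ and $p_*>0$ such that each $I_m$ can be coupled with a random interval $I_m'$ of the same law, with*
$$\sum_{m\le n}\mathbb P(I'_m\text{ is a partner of }I_m)\ge p_*n-o(n).$$

*Proof.* **Step 1: a block of digits that stays random given all later digits.** Fix $\theta$ with $\max(1/2,\alpha/\beta)<\theta<1$, and put
$$a=\frac{D(1-\theta)}2,\qquad c_1=\frac1{2q}\min\Big(\frac{\alpha a}{2q+1},\frac{1-\alpha}2\Big),\qquad c_2=\frac{ac_1}2,\qquad p=\lfloor c_1n\rfloor .$$
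The numbers $e_u=H(\omega_u\mid\omega_{u+1},\dots,\omega_n,N)$ lie in $[0,1]$ and sum to $Dn+o(n)$. Those with $u\le\theta n$ sum to at most $H(I_{\lfloor\theta n\rfloor}\mid N)\le D\theta n+o(n)$, by (3.6). Hence those with $\theta n<u\le(1-a)n$ sum to at least $an-o(n)$.

For large $n$, this range is covered by at most $1/c_1$ blocks of length $p$ ending in the range. So there is an integer $l\in(\theta n,(1-a)n]$ with
$$H(\omega_{l-p+1},\dots,\omega_l\mid\mathcal G)\ge c_2n,\qquad\mathcal G:=\sigma(\omega_{l+1},\dots,\omega_n,N).\tag{3.8}$$

**Step 2: from digits to derivatives.** Let $W_l(x)=\sum_{u<l}\lambda^u\phi(b^ux)$. Write $b^lx=j+z$ with $j$ an integer and $z\in[0,1)$. Then $z$ is $\mathcal G$-measurable, and $[j]_p$ encodes the block in (3.8). For $\nu\ge1$,
$$W_l^{(\nu)}(x)=\lambda^lb^{\nu l}\,\partial_z^{\nu-1}S_l(z,j),\qquad\|W_l^{(\nu)}\|_\infty\le C_\nu\lambda^lb^{\nu l}.\tag{3.9}$$
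Define
$$Y_m=\big(\lfloor Rb^{-\nu m}W_l^{(\nu)}(x)\rfloor\big)_{1\le\nu\le q},\qquad m_0=l+\Big\lceil\frac{\alpha(n-l)}{q+1/2}\Big\rceil .$$
Suppose two outcomes have the same $z$ and the same $Y_{m_0}$. By (3.9), for $0\le\nu<q$,
$$|\partial_z^\nu(S(z,j)-S(z,j'))|\le b^{q(m_0-l)-\alpha(n-l)}+C\kappa^l\le Cb^{-2qc_1n}.$$
For large $n$ this is less than $c_0b^{-qp}$, so $[j]_p=[j']_p$ by Lemma 2.1(b). Thus $H(Y_{m_0}\mid\mathcal G)\ge c_2n$. On the other hand $Y_n$ is bounded by (3.9), so $H(Y_n)=O(1)$.

**Step 3: this entropy is shared among many levels.** The vector $Y_m$ is a function of $Y_{m-1}$. Given $Y_m$, the vector $Y_{m-1}$ takes at most $b^{q^2}$ values. Telescoping gives
$$\sum_{m=m_0+r}^nH(Y_{m-r}\mid Y_m,\mathcal G)\ge rc_2n-O(1).$$
For each $m$ in this sum, let $x'$ be a conditionally independent copy of $x$ given $(Y_m,\mathcal G)$. Use primes for the quantities associated with $x'$; this defines $I_m'$. For all other $m$, put $I_m'=I_m$.

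Let $E_m$ be the event that $Y_{m-r}$ and $Y'_{m-r}$ differ by at least $2$ in some coordinate. Outside $E_m$, the vector $Y'_{m-r}$ leaves at most $3^q\le b^{2q}$ choices for $Y_{m-r}$. Therefore
$$H(Y_{m-r}\mid Y_m,\mathcal G)=H(Y_{m-r}\mid Y'_{m-r},Y_m,\mathcal G)\le1+2q+q^2r\,\mathbb P(E_m).$$
Fix $r$ with $rc_2/2\ge1+2q$. Then $\sum_m\mathbb P(E_m)\ge p_*n-O(1)$, where $p_*=c_2/(2q^2)$.

**Step 4: on $E_m$ the intervals are partners.** The shift $\Delta=x'-x$ lies in $b^{-l}\mathbb Z$. Hence $I_m'=I_m+\Delta$, and $W(\cdot+\Delta)-W=W_l(\cdot+\Delta)-W_l$. Put
$$z_0=b^m(x-a_{I_m}),\qquad d_0=R(f(x')-f(x)),\qquad d_\nu=Rb^{-\nu m}\big(W_l^{(\nu)}(x')-W_l^{(\nu)}(x)\big)$$
for $1\le\nu\le q$. Since $N=N'$ and $Y_m=Y_m'$, all $|d_\nu|$ are at most $1$. On $E_m$ we also have $\max_{\nu\ge1}|d_\nu|\ge b^{-qr}$. So these numbers define some $P\in\mathcal P$.

The function $g-P$ vanishes at $z_0$. By Taylor's theorem and (3.9),
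$$[g-P]_\beta\le CR\lambda^lb^{-(q+1)(m-l)}+2LRb^{-\beta m}\le Cb^{-\alpha(n-l)/(2q+1)}+Cb^{(\alpha-\beta\theta)n}.$$
This tends to $0$, so $I_m'$ is a partner of $I_m$ for large $n$. ∎

### 3.4 Most intervals are spread

Given $k$, call $I\in\mathcal D_m$, $m\le n-k$, *spread* if
$$\mathbb P(I_{m+k}\notin\mathcal E\mid I_m=I)\ge D/4$$
for every family $\mathcal E\subset\mathcal D_{m+k}$ with at most $2q$ members.

**Lemma 3.4.** *There is $k$ such that $\sum_{m\le n-k}\mathbb P(I_m\text{ is not spread})\le p_*n/2+o(n)$.*

*Proof.* Choose $k$ so large that $\log M_k\le Dk(1+p_*/4)$ and $1+\log(2q)\le Dk/4$. By (3.6), we always have $H(I_{m+k}\mid N,I_m=I)\le\log M_k$. If $I$ is not spread, then
$$H(I_{m+k}\mid N,I_m=I)\le H(I_{m+k}\mid I_m=I)\le1+\log(2q)+Dk/4\le Dk/2 .$$
The chain rule and Lemma 3.2 now give
$$kDn-o(n)\le\sum_{m\le n-k}H(I_{m+k}\mid I_m,N)\le kDn\Big(1+\frac{p_*}4\Big)-\frac{Dk}2\sum_{m\le n-k}\mathbb P(I_m\text{ is not spread}).$$
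Rearranging proves the lemma. ∎

We also need the following fact: *there is $\delta>0$ such that, for every $P\in\mathcal P$ and every complex $\zeta$ with $|\zeta|=1$,*
$$\{z\in[0,1]:|e^{iP(z)}-\zeta|\le\delta\}\ \text{ meets at most $2q$ intervals of }\mathcal D_k.\tag{3.10}$$
Otherwise compactness would give $P\in\mathcal P$ and $\zeta$ such that $e^{iP}=\zeta$ has a solution in the closures of $2q+1$ such intervals. But $P$ is nonconstant and $|P|<\pi$, so there are at most $q$ solutions, and each lies in at most two closures.

### 3.5 Partners cannot both be coherent

Let $K\ge k$ and $0<\tau<\min(1,\lambda^{-1}-1)$. Call $I\in\mathcal D_m$, $m\le n-K$, *coherent* if
$$\sum_{J\in\mathcal D_{m+K},\,J\subset I}Q(J)\le(1+\tau)Q(I).$$
In that case $Q^*(I)<\lambda^{-1}Q(I)$, so $Q(I)=\|V(I)\|$.

By (3.5), the sum above divided by $Q(I)$ equals $\mathbb E[b^{d(I_m)+\dots+d(I_{m+K-1})}\mid I_m=I]$. The defects lie in $[0,\alpha]$. So Lemma 3.2 and Markov's inequality give, for any fixed $K$ and $\tau$,
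$$\sum_{m\le n-K}\mathbb P(I_m\text{ is not coherent})=o(n).\tag{3.11}$$

**Lemma 3.5.** *If $K$ is large enough and $\tau,\eta$ are small enough, then a spread interval and a partner of it cannot both be coherent.*

*Proof.* Let $I\in\mathcal D_m$ be spread, let $I'=I+\Delta$ be a partner, and suppose both are coherent. Let $g$ and $P$ be as in (3.7), so $\|g\|_\infty,[g]_\beta\le4$. Put $h(u)=g(b^m(u-a_I))$. Then $v(u+\Delta)=U_{h(u)}v(u)$ on $I$.

Below, $J$ ranges over the members of $\mathcal D_{m+K}$ inside $I$, and $z_J=b^m(a_J-a_I)$. Write $\tilde B$ for the parent of a $b$-adic interval $B$. Telescoping down the tree gives
$$\begin{aligned}V(J+\Delta)=U_{h(a_J)}V(J)&+\sum_{s=1}^{n-m-K}\ \sum_{\substack{B\in\mathcal D_{m+K+s}\\B\subset J}}\big(U_{h(a_B)}-U_{h(a_{\tilde B})}\big)V(B)\\&+\sum_{\substack{B\in\mathcal D_n\\B\subset J}}\int_B\big(U_{h(u)}-U_{h(a_B)}\big)v(u)\,du .\end{aligned}$$
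By (3.4), the values $Q(B)$ at $s$ levels below $J$ sum to at most $\lambda^{-s}Q(J)$. By (3.3), the $s$-th term therefore has norm at most $Cb^{-\beta(K+s)}\lambda^{-s}Q(J)$. The last line obeys the same bound with $s=n-m-K$. Since $\beta>\alpha$, these bounds are summable. Using (3.3) once more,
$$\|V(J+\Delta)-e^{iP(z_J)}V(J)\|\le\varepsilon Q(J),\qquad\varepsilon=C(\eta+b^{-\beta K}),\tag{3.12}$$
where $C$ depends only on $b,\alpha,\beta$.

Put $A=Q(I)=\|V(I)\|$, $\pi_J=Q(J)/A$, $F_J=V(J)/Q(J)$ and $F=V(I)/A$. Then $\|F_J\|\le1=\|F\|$, $\sum\pi_JF_J=F$ and $\sum\pi_J\le1+\tau$. Consequently
$$\sum\pi_J\|F_J-F\|^2\le2\sum\pi_J-2\le2\tau,\qquad\text{so}\qquad\sum\pi_J\|F_J-F\|\le2\sqrt\tau .$$
Together with (3.12), this gives
$$\|V(I')\|/A\le\Big|\sum\pi_Je^{iP(z_J)}\Big|+2\sqrt\tau+2\varepsilon .$$

Choose $|\zeta|=1$ with $\bar\zeta\sum\pi_Je^{iP(z_J)}\ge0$. By (3.5), $\pi_J\ge\mathbb P(I_{m+K}=J\mid I_m=I)$. Since $I$ is spread, (3.10) shows that the $J$ with $|e^{iP(z_J)}-\zeta|>\delta$ have total weight at least $D/4$. Hence
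$$\Big|\sum\pi_Je^{iP(z_J)}\Big|=\sum\pi_J\Big(1-\tfrac12|e^{iP(z_J)}-\zeta|^2\Big)\le1+\tau-\frac{D\delta^2}8 .$$

On the other hand, coherence of $I'$ and (3.12) give
$$(1+\tau)\|V(I')\|\ge\sum\|V(J+\Delta)\|\ge\sum\|V(J)\|-2\varepsilon A\ge(1-2\varepsilon)A .$$
Thus
$$\frac{1-2\varepsilon}{1+\tau}\le1-\frac{D\delta^2}8+\tau+2\sqrt\tau+2\varepsilon .$$
Since $\delta$ does not depend on $K,\tau,\eta$, this is false for $K$ large and $\tau,\eta$ small. ∎

Fix such $K,\tau,\eta$. As $I'_m$ has the law of $I_m$, Lemma 3.5 gives, for $m\le n-K$,
$$\mathbb P(I_m'\text{ is a partner of }I_m)\le\mathbb P(I_m\text{ is not spread})+2\,\mathbb P(I_m\text{ is not coherent}).$$
Sum over $m$ and use Lemma 3.3, Lemma 3.4 and (3.11). We get $p_*n\le p_*n/2+o(n)$, a contradiction. This proves Proposition 3.1 and Theorem A. ∎

## 4. The optimal count of slopes

Let $0\le\alpha<1$ and let $\phi$ be scalar and nondegenerate. Let $\mathcal N_n$ be the maximum, over $z\in[0,1]$ and closed intervals $B$ of length $\kappa^n$, of
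$$\#\{0\le j<b^n:S_n(z,j)\in B\}.$$
The pigeonhole principle gives $\mathcal N_n\ge cb^{\alpha n}$. We show that this exponent is correct.

**Proposition 4.1.** $\limsup_n\frac1n\log\mathcal N_n\le\alpha$.

*Proof.* Let $T$ be the left shift on $\Omega=\{0,\dots,b-1\}^{\mathbb Z}$. Put
$$z(\omega)=\sum_{k\ge1}\omega_{-k}b^{-k},\qquad j(\omega)=(\omega_0,\omega_1,\dots),\qquad s(\omega)=S(z(\omega),j(\omega)).$$
The function $s$ is continuous, and (2.1) reads
$$s=S_m(z,j)+\kappa^m\,s\circ T^m.\tag{4.1}$$
Let $\mathcal A$ be the $\sigma$-algebra generated by $\omega_{<0}$ and $s$. For a $T$-invariant probability measure $\mu$, set $F(\mu)=H_\mu(\omega_0\mid\mathcal A)$.

**Step 1: $F(\mu)\le\alpha$ for every invariant $\mu$.** The ergodic component of $\omega$ is almost surely a function of $\omega_{<0}$. So $F(\mu)$ is the average of $F$ over the ergodic components. We may therefore assume that $\mu$ is ergodic, with entropy $h\le1$, and that $F=F(\mu)>0$.

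Put $J_k=(\omega_0,\dots,\omega_{k-1})$. By (4.1), $\mathcal A\vee\sigma(J_m)=T^{-m}\mathcal A$. So the conditional information of $J_k$ given $\mathcal A$ is a Birkhoff sum of the conditional information of $\omega_0$ given $\mathcal A$. In particular $H(J_k\mid\mathcal A)=kF$. By the ergodic theorem, the conditional probability given $\mathcal A$ of the observed word $J_k$ tends to $0$ almost surely.

Let $\omega'$ be a conditionally independent copy of $\omega$ given $\mathcal A$. Then $j\ne j'$ almost surely. By Lemma 2.1(a), the analytic function $G=S(\cdot,j)-S(\cdot,j')$ is not identically zero. It vanishes at $z=z(\omega)=z(\omega')$.

Let $X_k$ consist of $\omega_{-1},\dots,\omega_{-\lfloor(1-\alpha)k\rfloor}$. We claim that
$$H(X_k\mid J_k,J_k')=o(k).\tag{4.2}$$
Let $E_M$ be the event that $G^{(\nu-1)}(z)=0$ and $|G^{(\nu)}(z)|\ge1/M$ for some $1\le\nu\le M$. The zero at $z$ has finite order, so $\mathbb P(E_M)\to1$ as $M\to\infty$. The function $G_k=S_k(\cdot,j)-S_k(\cdot,j')$ is determined by $(J_k,J_k')$. On $E_M$, for $k$ large in terms of $M$, the point $z$ lies in one of the sets
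$$\{u\in[0,1]:|G_k^{(\nu-1)}(u)|\le C_M\kappa^k,\ |G_k^{(\nu)}(u)|\ge1/(2M)\},\qquad1\le\nu\le M .$$
Split $[0,1]$ into $O_M(1)$ intervals on which each $G_k^{(\nu)}$ varies by at most $1/(4M)$. By the mean value theorem, each such interval meets each of these sets in a set of diameter $O_M(\kappa^k)$. So on $E_M$, given $(J_k,J_k')$, the word $X_k$ takes $O_M(1)$ values. Therefore $H(X_k\mid J_k,J_k')\le O_M(1)+k\,\mathbb P(E_M^c)$, which proves (4.2).

Now $H(J_k'\mid\omega)=H(J_k\mid\mathcal A)=kF$, and $(X_k,J_k)$ is a block of consecutive digits. Hence
$$2hk+o(k)\ge H(X_k,J_k,J_k')\ge H(X_k,J_k)+H(J_k'\mid\omega)=(2-\alpha)hk+kF+o(k).$$
So $F\le\alpha h\le\alpha$.

**Step 2: from counts to measures.** Take $z$ and $B$ attaining $\mathcal N_n$, and a point $y\in B$. Define a random $\omega$ as follows. Its negative coordinates are fixed digits of $z$, and $j(\omega)$ is uniform among the $\mathcal N_n$ integers counted. Along a subsequence realising the limsup, the measures $\frac1n\sum_{m<n}\operatorname{law}(T^m\omega)$ converge to an invariant measure $\mu$.

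The number $\hat s_m=\kappa^{-m}(y-S_m(z,j))$ is a function of $J_m$. By (4.1), $|\hat s_m-s(T^m\omega)|\le C\kappa^{n-m}$. Let $\pi(\cdot\mid\omega_{<0},s)$ be any strictly positive probability vector on the digits that depends continuously on $(\omega_{<0},s)$. By the chain rule and Gibbs' inequality,
$$\log\mathcal N_n=\sum_{m<n}H(\omega_m\mid J_m)\le\sum_{m<n}\mathbb E\big[-\log\pi(\omega_m\mid(T^m\omega)_{<0},\hat s_m)\big].$$
By uniform continuity on compact sets, replacing $\hat s_m$ by $s(T^m\omega)$ changes the sum by $o(n)$. Hence
$$\limsup_n\tfrac1n\log\mathcal N_n\le\int-\log\pi(\omega_0\mid\omega_{<0},s)\,d\mu .$$
The infimum of the right side over $\pi$ is $F(\mu)$. To see this, approximate the conditional law of $\omega_0$ given $\mathcal A$ in $L^1$ by continuous probability vectors, and mix in a small multiple of the uniform vector. Step 1 finishes the proof. ∎

## 5. Proof of Theorem B

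On $H^1(\mathbb T)$, where $\mathbb T=\mathbb R/\mathbb Z$, we use the norms
$$\|v\|_{t,p}^2=\|v\|_2^2+t^{-2}\|v'-ipv\|_2^2\qquad(t>0,\ p\in\mathbb R).$$
For real $\Phi\in C^2(\mathbb T)$ and an integer $M\ge1$, put
$$\mathcal Lv(z)=\frac1M\sum_{j=0}^{M-1}e^{it\Phi(x_j)}v(x_j),\qquad x_j=x_j(z)=\frac{z+j}M .$$
This operator has norm at most $1$ on $L^2(\mathbb T)$.

**Lemma 5.1.** *Suppose that, for each $z$, every unit interval contains $\Phi'(x_j(z))$ for at most $\mathcal N$ values of $j$. Then, for $t\ge t_0(M,\|\Phi''\|_\infty)$ and all $p$,*
$$\|\mathcal Lv\|_2\le C(\mathcal N/M)^{1/2}\|v\|_{t,p},$$
*where $C$ is absolute.*

*Proof.* Take a Lipschitz partition of unity $(\chi_l)$ on $\mathbb T$, supported in arcs $B_l$ of length at most $1/(2+\|\Phi''\|_\infty)$, with each point in at most three arcs. Regard each arc as an interval in $\mathbb R$. Put $\tau=t/M$, and take $t_0$ so that $\operatorname{Lip}\chi_l\le\tau$.

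Fix $l$ and $z_l\in B_l$. Put $s_j=\Phi'(x_j(z_l))$ and
$$v_j(z)=\chi_l(z)\,e^{it\Phi(x_j)-i\tau s_jz-ipz/M}\,v(x_j).$$
On $B_l$ we have $|\Phi'(x_j)-s_j|\le1$, so
$$|v_j|\le|v(x_j)|,\qquad\tau^{-1}|v_j'|\le2|v(x_j)|+t^{-1}|(v'-ipv)(x_j)| .$$
By Plancherel's theorem and the Cauchy–Schwarz inequality,
$$M^2\|\chi_l\mathcal Lv\|_2^2=\Big\|\sum_je^{i\tau s_jz}v_j\Big\|_2^2\le\Big(\sup_y\sum_j\frac1{1+(y-s_j)^2}\Big)\sum_j\big(\|v_j\|_2^2+\tau^{-2}\|v_j'\|_2^2\big).$$
The supremum is at most $C\mathcal N$. Summed over $l$, the last factor is at most $CM\|v\|_{t,p}^2$. ∎

**One block.** Fix $\theta$ with $\alpha\rho<\theta<\min(\frac{1-\alpha}2,1-\gamma)$. By compactness of the sphere, it is enough to treat directions $\mathbf e=\xi/|\xi|$ in a neighbourhood of a fixed $\mathbf e_0$.

Let $M=b^m$ and $\Phi_*(x)=\sum_{k<m}\lambda^k\,\mathbf e_0\cdot\phi(b^kx)$. Then $\Phi_*'(x_j(z))=\kappa^{-m}S_m(z,j)$, where $S_m$ is formed from $\mathbf e_0\cdot\phi$. So if $\|\Phi-\Phi_*\|_{C^2}\le1$, then Lemma 5.1 applies with $\mathcal N=3\mathcal N_m$, and $\|\Phi'\|_\infty\le C\kappa^{-m}$. We also have
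$$(\mathcal Lv)'-i\tfrac pM\mathcal Lv=\tfrac1M\mathcal L(v'-ipv)+\tfrac{it}M\mathcal L(\Phi'v).$$
Let $t'\ge\lambda^mt/2$, so that $t/(Mt')\le2\kappa^m$. Apply Lemma 5.1 to $v$ and to $\Phi'v$. For $t\ge t_0(m)$, we get
$$\|\mathcal Lv\|_{t',p/M}\le C\big(\kappa^m+(\mathcal N_mb^{-m})^{1/2}\big)\|v\|_{t,p},$$
with $C$ independent of $m$. By Proposition 4.1 we can fix $m$, and then $t_0\ge1$, so that
$$\|\mathcal Lv\|_{t',p/M}\le b^{-\theta m}\|v\|_{t,p}\qquad(t\ge t_0,\ t'\ge\lambda^mt/2).\tag{5.1}$$

**Iteration.** Choose $n_0$ and a neighbourhood of $\mathbf e_0$ such that the following holds for $n\ge n_0$ and $\mathbf e$ in that neighbourhood. We have $a_{n+m}/a_n\ge\lambda^m/2$, and the function
$$\Phi_n(x)=\sum_{k<m}\frac{a_{n+k}}{a_n}\,\mathbf e\cdot\phi(b^kx)$$
is within $1$ of $\Phi_*$ in $C^2$. Put $t_n=|\xi|a_n$ and
$$u_n(x)=\exp\Big(i\xi\cdot\sum_{k\ge0}a_{n+k}\phi(b^kx)\Big).$$
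Then $u_n(x)=e^{it_n\Phi_n(x)}u_{n+m}(b^mx)$. Hence $\int_{\mathbb T}u_nv=\int_{\mathbb T}u_{n+m}\,\mathcal Lv$, where $\mathcal L$ is formed from $t_n$ and $\Phi_n$.

Let $n_*$ be the first index with $t_{n_*}<t_0$. Apply (5.1) until the index reaches or passes $n_*$, and then use $|u_k|=1$. This gives, for every $p$,
$$\Big|\int_{\mathbb T}u_nv\Big|\le b^{-\theta(n_*-n)}\|v\|_{t_n,p}\qquad(n_0\le n<n_*).\tag{5.2}$$
Since $\theta/\rho>\alpha$, we have $a_n\ge cb^{-n\theta/\rho}$ for all $n$. Therefore $b^{-\theta n_*}\le C|\xi|^{-\rho}$.

**Localisation.** Let $n\ge n_0$. Let $\chi$ be supported in a subinterval of $[0,1]$ of length at most $b^{-n}$, with $|\chi|\le1$ and $\operatorname{Lip}\chi\le Cb^n$. We claim that
$$\Big|\int\chi(r)\,e^{i\xi\cdot(w+\psi)(r)+ipr}dr\Big|\le C(1+\operatorname{Lip}\psi)\,b^{-(1-\theta)n}|\xi|^{-\rho}.\tag{5.3}$$
For $n\ge n_*$, this follows from the trivial bound $b^{-n}$.

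For $n<n_*$, put $w_n(r)=\sum_{k<n}a_k\phi(b^kr)$. The integral equals $b^{-n}\int_{\mathbb T}u_nv$, where $v$ is the periodisation of
$$z\mapsto\chi(r)\,e^{i\xi\cdot(w_n+\psi)(r)+ipr},\qquad r=b^{-n}z .$$
The ratios of successive terms of $a_nb^n$ tend to $b\lambda>1$. So $\operatorname{Lip}w_n\le Ca_nb^n$ and $a_nb^n\ge c$. As $t_n\ge1$, it follows that $\|v\|_{t_n,\,pb^{-n}}\le C(1+\operatorname{Lip}\psi)$. Now (5.2) gives (5.3).

By subdividing, we may assume $t-s\le b^{-n_0}$ in Theorem B. A Whitney partition of unity writes $\mathbf 1_{(s,t)}$ as a sum of functions $\chi$ as above, with $b^{-n}\le t-s$ and boundedly many terms for each $n$. Summing (5.3) gives the bound $C(1+\operatorname{Lip}\psi)|t-s|^{1-\theta}|\xi|^{-\rho}$. Since $1-\theta>\gamma$, Theorem B follows. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 1.* For intervals $I\subset[0,1]$ and $B\subset\mathbb R$, Theorem A gives
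$$|I\cap f^{-1}(B)|\le C|I|^{1-\alpha}|B|.\tag{6.1}$$
So the lift of Lebesgue measure to the graph gives mass at most $Cr^{2-\alpha}$ to each square of side $r$. By the mass distribution principle, the graph has positive $\mathcal H^{2-\alpha}$ measure.

Let $\delta\le|I|$. Since $f$ is $\alpha$-Hölder, (6.1) applied to enlarged intervals shows that $I\cap f^{-1}(B)$ meets at most
$$C|I|^{1-\alpha}(|B|+\delta^\alpha)/\delta\tag{6.2}$$
grid intervals of length $\delta$. Take $|I|=|B|=r$. Over each such grid interval, the part of the graph in $I\times B$ is covered by $C\min(r,\delta^\alpha)/\delta$ squares of side $\delta$. The total is at most $C(r/\delta)^{2-\alpha}$. This bounds the Assouad dimension by $2-\alpha$ and shows that the graph has finite $\mathcal H^{2-\alpha}$ measure, proving part 1.

Taking $B=\{y\}$ in (6.2) gives $\mathcal H^{1-\alpha}(f^{-1}(y))\le C$. The Stieltjes measure of $t\mapsto\ell_{[0,t]}(y)$ is supported on $f^{-1}(y)$, by continuity of the local time in $y$. It gives mass at most $C|I|^{1-\alpha}$ to each interval $I$. Hence $\mathcal H^{1-\alpha}(f^{-1}(y))\ge c\,\ell_{[0,1]}(y)$. The set $\{\ell_{[0,1]}>0\}$ is open and has full occupation measure, so it is dense in the range. ∎

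*Proof of Corollary 2.* Solutions starting in a bounded set stay in a bounded set. So in the first case we may cut off $v$ and assume $v\in L^2$. In both cases, Theorem B then applies with some $\gamma>1/2$ and some $\rho$ such that
$$\int|\hat v(\xi)|(1+|\xi|)^{1-\rho}\,d\xi<\infty .$$
In the first case we take $\rho>1+d/2$, which is possible because $\alpha<1/(d+3)$.

Write $x=w+\psi$, so that $\operatorname{Lip}\psi\le\|v\|_\infty$. Let $\psi_0,\psi_1$ be two paths with this Lipschitz bound, and put $g=\psi_1-\psi_0$ and $\psi_u=\psi_0+ug$. With a suitable normalisation of $\hat v$,
$$\int_s^t\big(v(w+\psi_1)-v(w+\psi_0)\big)dr=\int\hat v(\xi)\int_0^1\!\!\int_s^ti\,\xi\cdot g(r)\,e^{i\xi\cdot(w+\psi_u)(r)}\,dr\,du\,d\xi .$$
In the second case this is Fourier inversion. In the first it is Plancherel's theorem, since the occupation measures have $L^2$ densities.

As $2\gamma>1$, Young's integral inequality and Theorem B bound the innermost integral by
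$$C(1+|\xi|)^{1-\rho}|t-s|^\gamma\big(|g(s)|+[g]_\gamma|t-s|^\gamma\big).$$
Thus, on any interval $[s_0,s_0+\tau]$,
$$\Big[\int_{s_0}^{\cdot}\big(v(w+\psi_1)-v(w+\psi_0)\big)dr\Big]_\gamma\le C\big(|g(s_0)|+\tau^\gamma[g]_\gamma\big).$$
The $\|v\|_\infty$-Lipschitz paths with a given initial value form a complete space for the metric $[\cdot]_\gamma$, and the Picard map preserves it. For $C\tau^\gamma\le1/2$ that map is a contraction. The same inequality gives Lipschitz dependence on the initial value. Repeating over finitely many intervals finishes the proof. ∎
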